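\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\def\bc{\begin{center}} \def\ec{\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\R{\mathbb R} \def\F{\mathcal F} \def\M{\mathcal M}
\def\la{\lambda} \def\ph{\varphi} \def\d{\delta} \def\pl{\partial}
\def\Th{\Theta} \def\Om{\Omega} \def\a{\alpha} \def\iy{\infty}
\def\bA{\mathbf A} \def\bU{\mathbf U} \def\bV{\mathbf V} \def\bs{\mathbf s}
\def\Op{\mathrm{Op}} \def\noi{\par\medskip\noindent}

\bc{\bf\large Hydrodynamics of the Attractive Bose Gas on the Line}\ec

\bc{\bf I. Introduction}\ec

In this paper we derive from the Schr\"odinger equation the large-scale motion of one-dimensional bosons with an attractive $\d$-function interaction. The number of particles, the size of the cloud and the time are all of order $L$, and $L\to\iy$ with the coupling fixed. We prove that (1) the local densities of the bound states of all sizes obey the equations of generalized hydrodynamics, at any density and for all macroscopic times; and (2) the theorem applies to an inhomogeneous condensate, and so determines its limiting particle density for all time. Neither local equilibrium nor the string hypothesis is assumed.

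Tracy and Widom found Green's function for the repulsive gas on the line \cite{TW1} and on the half-line \cite{TW2}. Prolhac and Spohn \cite{PS} continued the first formula to attractive coupling. These formulas solve the initial value problem for each number $N$ of particles. But they have at least $N!$ oscillating terms, and they do not show how a gas of positive density moves.

Generalized hydrodynamics \cite{BCDF,CDY} predicts the answer. The equations for the attractive gas are in \cite{DYC,KBC}, a wave-packet argument for them is in \cite{DH}, and the bound states have been observed in experiment \cite{Ho}. Limit theorems are known for hard rods \cite{BDS}, the box-ball system \cite{CS}, and the Toda lattice at small density \cite{AN}, all of which are classical. Bulchandani and Essler \cite{BE} derived the transport equation of the quantum Calogero model, where collisions do not change the effective velocities, and asked about models where they do. We know of no earlier proof for the attractive gas. It has infinitely many species of bound states and a ground state energy of order $-N^3$, so it has no ordinary thermodynamics to start from.

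We begin with what is known about the spectrum, then state the prediction, and then describe the results.

By a change of scale the attractive Lieb-Liniger \cite{LL} Hamiltonian becomes
\[H=-\sum_j\frac{\pl^2}{\pl x_j^2}-2\sum_{j<l}\d(x_j-x_l).\]
It acts on the Fock space $\F$, whose $N$-particle part is $L^2$ of the region $x_1<\cdots<x_N$. For $\Psi$ of bounded support put $\hat\Psi(k)=\int B_k(x)\Psi(x)\,dx$, where
\be B_k(x)=\sum_{\sigma\in\mathbb S_N}\ \prod_{j<l}\Big(1+\frac{i}{k_{\sigma(j)}-k_{\sigma(l)}}\Big)\prod_je^{-ik_{\sigma(j)}x_j}.\label{B}\ee
An {\it $n$-string} with center $p\in\R$ is the set of numbers $p+i(n+1-2j)/2$, $1\le j\le n$. It represents a bound state of $n$ particles. A {\it configuration} $\bs$ is a finite collection of strings $(n_1,p_1),\ldots,(n_\ell,p_\ell)$, and $\hat\Psi(\bs)$ is the value of $\hat\Psi$ on their union. The Plancherel theorem \cite{Ox,HO,Do,PS} says that $\Psi\mapsto\hat\Psi$ extends to a unitary map from $\F$ onto the $L^2$ space of configurations with measure
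\be\sum_{\ell}\frac1{\ell!}\sum_{n_1,\ldots,n_\ell}\ \prod_{j<l}\omega_{n_jn_l}(p_j-p_l)^2\prod_j\frac{dp_j}{2\pi n_j},\qquad
\omega_{nm}(u)^2=\frac{4u^2+(n-m)^2}{4u^2+(n+m)^2}.\label{Pl}\ee
It takes $H$ to multiplication by $\sum_j[n_jp_j^2-(n_j^3-n_j)/12]$.

With $d_l=|n-m|+2l-1$, define
\be\theta_{nm}(u)=\sum_{l=1}^{\min(n,m)}\frac{d_l}{u^2+d_l^2/4},\qquad T_{nm}=\theta_{n+1,m}+\theta_{n-1,m}.\label{T}\ee
For a sequence $\ph=(\ph_m)$ of functions or measures write $(T\ph)_n=\sum_mT_{nm}*\ph_m$, and similarly $\theta\ph$. The prediction is that the density $\rho_n(x,t;p)$ of $n$-strings with center $p$ satisfies
\be\pl_t\rho_n+\pl_xj_n=0,\qquad j_n\,\big(n-(T\rho)_n\big)=\rho_n\,\big(2np-(Tj)_n\big).\label{GHD}\ee
The second equation is the usual one for the effective velocity $j_n/\rho_n$. We use the integrated form \cite{DSY,HD}, which requires no smoothness. It is an equation for the height $\Phi_n=\int_{-\iy}^x\rho_n$:
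\be\Phi_n(p)=G_n\big(nx-2npt-(T\Phi)_n(p),\ p\big),\qquad G_n(y,p)=\int_{-\iy}^yf_n(y',p)\,dy'.\label{FP}\ee
Here the $f_n$ are determined by the initial data.

The microscopic height at $x$ is found by discarding the particles to the right of $Lx$ and counting the strings in what remains. We show that if it obeys a law of large numbers at time zero, then it obeys one at time $Lt$, and the limit is the unique solution of (\ref{FP}). The precise statement is in Section II, where it is deduced from three lemmas. These are proved in Sections III and IV. Condensates are treated in Section V. Walls and external potentials are not considered.

The method is to pass a spin through the gas. The resulting operators are the fused monodromy matrices of the inverse scattering method \cite{Sk,KRS}. For attractive coupling they are unitary, being the scattering operators of the Dicke model \cite{RY,Ma}. The idea that their logarithmic derivatives determine the string densities comes from \cite{IQDB}, and operators for the bound states go back at least to \cite{Sm}. The two main new steps are an additivity estimate in operator norm (Lemma 1) and a formula which writes the annihilation operator of a string as an integral of bounded operators along the line (Lemma 5). Together they locate the strings of an arbitrary state.

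\bc{\bf II. The Hydrodynamic Limit}\ec

Fix $R$. From now on a state is a sequence of unit vectors in $\F$, indexed by $L\to\iy$, with at most $RL$ particles. Let $\M$ be the set of sequences $\ph=(\ph_n)_{n\ge1}$ of positive measures on $\R$ with
\[|\ph|:=\sum_nn\,\ph_n(\R)\le R.\]
With vague convergence of each $\ph_n$ it is a compact metric space. We identify an absolutely continuous measure with its density. A configuration defines the element $\nu\in\M$ for which $\nu_n$ has mass $1/L$ at the center of each $n$-string.

Let $\F(I)\subset\F$ be the Fock space over an interval $I$, and let $\Om$ be the vacuum. A cut at $Lx$ gives $\F=\F^-\otimes\F^+$ with $\F^-=\F(-\iy,Lx)$. Since $\F^-\subset\F$, we may regard $\Psi$ as a vector in $\F\otimes\F^+$. The Bethe transform in the first factor then makes $\nu$ a random element $\nu(x)$ of $\M$. Note that $L\,|\nu(x)|$ is the number of particles to the left of $Lx$. We say that $\Psi$ {\it has height $\ph$ at $x$} if $\nu(x)\to\ph$ in probability. The value $x=\iy$ is allowed.

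\noi{\bf Theorem 1}. Suppose $\Psi_0$ has a height $\Phi^0(x)$ at every $x\in(-\iy,\iy]$, and that $\Phi^0(x)$ tends to $0$ as $x\to-\iy$ and to $\Phi^0(\iy)$ as $x\to\iy$.

(a) There are unique densities $f_n(y,p)$, with $0\le f_n\le1/2\pi$ and $\sum n\iint f_n<\iy$, such that $\Phi^0(x)$ solves (\ref{FP}) with $t=0$ for all $x$.

(b) For all real $x$ and $t$, equation (\ref{FP}) has a unique solution $\Phi(x,t)$, and $\Psi_t=e^{-iLtH}\Psi_0$ has height $\Phi(x,t)$ at $x$.

(c) If $x<x'$ then $0\le\Phi_n(x',t)-\Phi_n(x,t)\le n(x'-x)/2\pi$. If in addition $N/L\to|\Phi^0(\iy)|$ in probability, then the number of particles to the left of $Lx$ at time $Lt$, divided by $L$, tends in probability to $|\Phi(x,t)|$.

\noi{\bf Remark}. By (c) the function $x\mapsto|\Phi(x,t)|$ is absolutely continuous, so the gas does not collapse. The differential equations (\ref{GHD}) hold almost everywhere if
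\be\sum_nn^2\int(1+p^2)\,\bar f_n(p)\,dp<\iy,\qquad \bar f_n(p)=\operatorname*{ess\,sup}_yf_n(y,p).\label{env}\ee
This is shown at the end of the section.

\noi{\bf Proof}. We introduce two families of operators and state three lemmas about them. Then we prove uniqueness for (\ref{FP}), followed by (a), (b) and (c).

Let $A_n(\la)$ be the operator which multiplies $\hat\Psi(k)$ by
\be\prod_j\frac{k_j-\la+in/2}{k_j-\la-in/2}.\label{A}\ee
An $m$-string with center $p$ contributes $\prod_l(p-\la+id_l/2)/(p-\la-id_l/2)$. So $A_n(\la)$ is a contraction for ${\rm Im}\,\la\ge0$. For real $\la$ it is unitary, and
\[\Th_n(\la):=-iA_n(\la)^*A_n'(\la)=L\,(\theta\nu)_n(\la).\]
Let $\Th_n^I(\la)$ be the compression of $\Th_n(\la)$ to $\F(I)$, acting on that factor of $\F(I)\otimes\F(I^c)$.

We have $\theta_{nm}\le4\min(n,m)$. Hence $\Th_n\le4N$ and $T\ph\le8|\ph|$, and $(\theta\ph)_n(\la)$ is a continuous function of $\ph\in\M$. The Fourier transform of $\theta_{nm}$ is $2\pi\sum_le^{-d_l|s|/2}$. As a matrix this is $2\pi\,(2\cosh\frac s2-\mathcal J)^{-1}$, where $\mathcal J$ is the adjacency matrix of the positive integers. So $\theta\ph$ determines $\ph$, even for signed $\ph$. Since $T=\mathcal J\theta$ and $\|\mathcal J\|=2$, we also get
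\be\langle\ph,T\ph\rangle\ge-\pi\,\|\ph\|_2^2\label{pos}\ee
for real $\ph\in\oplus_nL^2(\R)$ with $\sum n\|\ph_n\|_1<\iy$.

The annihilation operator of an $n$-string is defined by
\be(Z_n(\la)\Psi)^\wedge(\bs)=(2\pi n)^{-1/2}\,A_n(\la+i/2;\bs)\ \hat\Psi\big(\bs\cup(n,\la)\big),\label{Z}\ee
where $A_n(\cdot\,;\bs)$ is the multiplier (\ref{A}). An $m$-string contributes $\omega_{nm}(p-\la)^2$ to $|A_n(\la+i/2;\bs)|^2$. So by (\ref{Pl}), $\|Z_n(\la)\Psi\|^2\,d\la$ is the expected number of $n$-strings with center in $d\la$. In particular $Z_n:\F\to L^2(\R;\F)$ has norm at most $\sqrt N$ on $N$-particle vectors.

By a {\it symbol} we mean a smooth function $h(y,p)$ which has compact support in $p$ and is independent of $y$ near $y=\iy$ and near $y=-\iy$. Let $\Op(h)$ be its Weyl quantization with $p=\la$ and $y=(i/L)\,d/d\la$. Suppose $v(\la)$ is a sequence of Hilbert space valued functions, bounded in $L^2$. Then along a subsequence $\langle v,\Op(h)v\rangle\to\int h\,d\mu$ for a positive measure $\mu$ on $[-\iy,\iy]\times\R$, which we call the {\it measure of $v$}. We use the following standard consequences of the semiclassical calculus \cite[Chs.~4, 5]{Zw}.
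\begin{itemize}
\item The measure is local in $\la$, so bounds in $L^2_{\rm loc}$ are enough to define it. Its $p$-marginal is the vague limit of $\|v(\la)\|^2d\la$.
\item The support for a sum lies in the union of the supports. If two measures are mutually singular, the measure of the sum is their sum.
\item The support is not enlarged if $v(\la)$ is multiplied by a norm-smooth family of bounded operators independent of $L$.
\end{itemize}
We define
\[W_n(h)=L^{-1}Z_n^*\,\Op(h)\,Z_n,\]
which has norm $O(1)$. We say $\Psi$ {\it has measures $\mu_n$} if $\langle\Psi,W_n(h)\Psi\rangle\to\int h\,d\mu_n$ for all $n$ and $h$.

\noi{\bf Lemma 1}. If an interval $I$ is divided into $\ell$ intervals $I_j$, then
\[\Big\|\Th_n^I(\la)-\sum_j\Th_n^{I_j}(\la)\Big\|\le c_n\,\ell,\]
where $c_n$ depends only on $n$. In particular $\Th_n-\Th_n^I$ has norm $O(1)$ on $\F(I)$.

\noi{\bf Lemma 2}. If $I=(-\iy,Lx)$ with $x\le\iy$, then $\|[\Th_m^I(\la),W_n(h)]\|=O(\sqrt L)$.

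\noi{\bf Lemma 3}. Suppose $\Psi$ has height $\ph$ at $x$ and has measures $\mu_n$. If $x=\iy$, then $\mu_n$ has marginal $\ph_n$, and $\mu_n\le dy\,dp/2\pi$ on $\R^2$. If $x<\iy$, then $\ph_n$ is the marginal of the restriction of $\mu_n$ to
\[\{(y,p):-\iy\le y<nx-(T\ph)_n(p)\}.\]

We record a consequence of the first two lemmas. Fix $x$. For $\chi\in C(\M)$ let $\chi^-$ be the compression of $\chi(\nu)$ to $\F^-$. Then
\be\big\|(\chi(\nu)-\chi^-)|_{\F^-}\big\|\to0,\qquad\big\|[\chi^-,W_n(h)]\big\|\to0.\label{chi}\ee
Indeed, the $\chi$ with these properties form a closed algebra. It contains the constants and the real functions $(\theta\ph)_m(\la)$, which separate points. So the Stone-Weierstrass theorem applies. It follows that $\Psi$ has height $\ph$ at $x$ if and only if $(\chi^--\chi(\ph))\Psi\to0$ for all $\chi$. It is enough to check this for the functions $(\theta\ph)_m(\la)$.

\noi{\bf Uniqueness}: Let the $f_n$ satisfy the bounds in (a). Let $\d\Phi$ be the difference of two solutions of (\ref{FP}), with the same $t$ and with values of $x$ differing by $\d x$. Since $G_n$ is nondecreasing in $y$ with slope at most $1/2\pi$, we have pointwise
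\[2\pi\,(\d\Phi_n)^2\le\d\Phi_n\,\big(n\,\d x-(T\d\Phi)_n\big).\]
The right side is integrable in $p$ and summable in $n$. By (\ref{pos}),
\be\pi\,\|\d\Phi\|_2^2\le|\d x|\sum_nn\iint f_n.\label{est}\ee
This gives uniqueness, and also continuity in $x$.

\noi{\bf Part (a)}: Let $\Psi$ be any state with the heights $\Phi^0(x)$, and pass to a subsequence on which it has measures $\mu_n$. Letting $x\to\pm\iy$ in Lemma~3 shows that $\mu_n$ has no mass at $y=\pm\iy$. So $\mu_n=f_n\,dy\,dp$ with $0\le f_n\le1/2\pi$, and Lemma~3 becomes (\ref{FP}) with $t=0$.

By (\ref{est}), $nx-(T\Phi^0(x))_n(p)$ is continuous in $x$, and it differs from $nx$ by at most $8R$. Its values at rational $x$ are therefore dense in $\R$. So (\ref{FP}) determines $G_n(\cdot,p)$ for almost every $p$. This proves (a). It also shows that every state with the heights $\Phi^0(x)$ has the measures $f_n\,dy\,dp$.

\noi{\bf Part (b)}: Let $\mathcal D$ be the linear space of bounded sequences $\Psi$, with at most $RL$ particles, such that $(\chi^--\chi(\Phi^0(x)))\Psi\to0$ for all $x$ and $\chi$. Put $Y=W_n(h)-\iint hf_n$. We have just seen that $\langle\Psi,Y\Psi\rangle\to0$ on $\mathcal D$. By polarization $\langle\Psi',Y\Psi\rangle\to0$ for $\Psi,\Psi'\in\mathcal D$. By (\ref{chi}) we may take $\Psi=\Psi_0$ and $\Psi'=Y\Psi_0$. Hence $Y\Psi_0\to0$.

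It follows from (\ref{Z}) that $e^{iLtH}Z_n(\la)e^{-iLtH}$ equals $e^{-iLtn\la^2}Z_n(\la)$ times a constant phase. So conjugation by the dynamics replaces $h(y,p)$ by $h(y+2npt,p)$ in $W_n(h)$. Therefore
\be\Big(W_n(h)-\iint h(y,p)\,f_n(y-2npt,p)\,dy\,dp\Big)\Psi_t\to0.\label{Wt}\ee

Fix $x$. Pass to a subsequence on which the law of $\nu(x)$ in the state $\Psi_t$ converges, and let $\ph$ be any point in the support of the limit. Take $\chi\ge0$ supported near $\ph$, with $\chi(\ph)=1$. By (\ref{chi}), $\|\chi^-\Psi_t\|$ is bounded away from zero. Also by (\ref{chi}), the normalized vector $\chi^-\Psi_t$ still satisfies (\ref{Wt}), and in it $\nu(x)$ lies in the support of $\chi$ with probability tending to one.

Now shrink the support of $\chi$ and use a diagonal argument with a countable dense set of symbols. We obtain a state which has height $\ph$ at $x$ and has the measures $f_n(y-2npt,p)\,dy\,dp$. By Lemma~3, $\ph$ solves (\ref{FP}). So a solution exists. By uniqueness every limit law of $\nu(x)$ is concentrated on it, and this proves (b).

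\noi{\bf Part (c)}: Define the random measure $\nu$ for the interval $I=(Lx,Lx')$, where $x'\le\iy$, as we did for a half-line. Put $\Phi(\iy,t)=\Phi^0(\iy)$. This is the height of $\Psi_t$ at $\iy$, since the configuration is conserved. Let $\d\Phi=\Phi(x',t)-\Phi(x,t)$. By Lemma~1 and (b), $(\theta\nu)_m(\la)\to(\theta\,\d\Phi)_m(\la)$ in probability. Since $\M$ is compact and $\theta$ is injective, $\d\Phi\in\M$ and $\nu\to\d\Phi$. In particular $\d\Phi\ge0$. Then $T\d\Phi\ge0$, and (\ref{FP}) gives the upper bound.

Take $x'=\iy$, and let $N^\pm$ be the numbers of particles on the two sides of $Lx$. The mass $|\ph|$ is lower semicontinuous on $\M$. So in probability
\[N^-/L\ge|\Phi(x,t)|-o(1),\qquad N^+/L\ge|\Phi^0(\iy)|-|\Phi(x,t)|-o(1).\]
The sum of the left sides tends to $|\Phi^0(\iy)|$, so both bounds are sharp. The theorem is proved, given the three lemmas.

\medskip
We return to the Remark. Assume (\ref{env}), put $b_n=nx-2npt$, and let $\d$ denote the difference between two points $(x,t)$. Then $\d\Phi=\gamma\,(\d b-T\d\Phi)$ with $0\le\gamma_n\le\bar f_n$. The quantity $Q=\sum\int\gamma\,(\d b-T\d\Phi)^2$ is finite, and $\|\d\Phi\|_2^2\le Q/2\pi$. By (\ref{pos}),
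\[Q=\langle\d\Phi,\d b\rangle-\langle\d\Phi,T\d\Phi\rangle\le Q^{1/2}\Big(\sum\int\bar f\,\d b^2\Big)^{1/2}+Q/2.\]
So $Q=O(\d x^2+\d t^2)$, and $\sum n\|\d\Phi_n\|_1=O(Q^{1/2})$ by the Schwarz inequality. Hence $T\Phi$ is Lipschitz in $(x,t)$, uniformly in $n$ and $p$. Therefore $\Phi_n(p)$ is Lipschitz with constant $O(n(1+|p|)\bar f_n(p))$. So $\rho=\pl_x\Phi$ and $j=-\pl_t\Phi$ exist almost everywhere, and $T\Phi$ may be differentiated under the integral sign. Since $|\d\Phi_n|\le|\d(b-T\Phi)_n|/2\pi$, the gradients of $\Phi_n$ and $(b-T\Phi)_n$ are parallel. This is (\ref{GHD}).

\bc{\bf III. Auxiliary Spins}\ec

By a {\it probe} we mean a finite-dimensional Hilbert space $V$ with operators $E,F,K$ and a self-adjoint $M$ with nonnegative integer eigenvalues, such that $[M,E]=E$, $[M,F]=-F$ and $[M,K]=0$. Let $\psi(x),\psi^\dagger(x)$ be the field operators and put $X(x)=E\,\psi(x)+F\,\psi^\dagger(x)$. On $V\otimes\F$ define
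\[U(a,b)=\sum_{r\ge0}\ \int\limits_{a<x_1<\cdots<x_r<b}:e^{K(b-x_r)}X(x_r)\cdots e^{K(x_2-x_1)}X(x_1)\,e^{K(x_1-a)}:\,dx.\]
The normal ordering applies only to the fields. This operator acts on the factor $V\otimes\F(a,b)$ and conserves $M+N$. On each sector the sum is finite and its terms are bounded. It solves the quantum stochastic differential equation $dU=(E\,\psi+F\,\psi^\dagger+K)\,db\ U$ and has the following properties.
\begin{itemize}
\item[(i)] $U(a,c)=U(b,c)\,U(a,b)$.
\item[(ii)] A map between probes which intertwines $E,F,K$ intertwines $U$.
\item[(iii)] $U_1U_2$ is the operator of the probe $V_1\otimes V_2$ with $E=E_1+E_2$, $F=F_1+F_2$ and $K=K_1+K_2+E_1F_2$.
\item[(iv)] $U$ is unitary if $F=-E^*$ and $K+K^*=-EE^*$.
\end{itemize}
The first two are immediate. The third is Wick's theorem, each contraction giving a factor $E_1F_2\,dx$. The fourth is the unitarity theorem of Hudson and Parthasarathy \cite{HP}.

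Let $V_n$ be the representation of spin $n/2$. It has an orthonormal basis $e_0,\ldots,e_n$ with $Me_j=je_j$ and $S^+e_{j-1}=\sqrt{j(n+1-j)}\,e_j$, and $S^-=(S^+)^*$. The probe $V_n(\la)$ is given by
\[E=S^+,\qquad F=-S^-,\qquad K=i\la M-\tfrac12S^+S^-.\]
Its operator $U_n(a,b;\la)$ is unitary for real $\la$. We write $g$ for $e_0$, and also for $e_0\otimes\cdots\otimes e_0$. In a product of these probes, with $S^\pm$ the total spin operators, (iii) gives
\be K=\sum_ji\la_jM_j-\tfrac12S^+S^--\tfrac12\sum_{j<l}\Delta_{jl},\qquad\Delta_{jl}=S_j^+S_l^--S_l^+S_j^-.\label{K}\ee
For fixed $n$ we put
\[\bV(\la)=V_{n+1}(\la)\otimes V_{n-1}(\la),\qquad\bU=U_{n+1}U_{n-1},\qquad\bA=A_{n+1}A_{n-1}.\]
By (\ref{T}) and (\ref{A}),
\be\bA'(\la)=iL\,(T\nu)_n(\la)\,\bA(\la),\qquad\bA(\la)=A_n(\la+i/2)\,A_n(\la-i/2).\label{bA}\ee

Consider $V_n(\la)$ or $\bV(\la)$ with ${\rm Im}\,\la>-1/2$. The matrix $K$ is triangular, $Kg=0$, and its other eigenvalues have negative real part. Therefore
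\[U(0,b)(v\otimes\Om)\to g\otimes J_\la v\qquad(b\to\iy)\]
exponentially fast. The vector $J_\la v\in\F(0,\iy)$ has at most $2n$ particles. Its wave function $g^*Fe^{K(x_r-x_{r-1})}\cdots Fe^{Kx_1}v$ decays exponentially. Moreover $J_\la=e^{i\la\sum x_j}J_0$. So for real $\la$ the map $J_\la$ is an isometry whose derivatives in $\la$ are bounded.

The same argument for $U(a,0)^*$, with $\la$ real, gives an isometry $I_\la:V\to\F(-\iy,0)$ with the same properties, such that
\be w(\la)\,I_\la v=v\otimes\Om.\label{I}\ee
Here $w(\la)=U(-\iy,0;\la)\,g$ is the isometry from $\F(-\iy,0)$ to $V\otimes\F(-\iy,0)$ which equals $U(a,0;\la)\,g$ on $\F(a,0)$.

The next lemma is known in the inverse scattering method. We prove it in the form we need.

\noi{\bf Lemma 4}. Let $\Psi$ have bounded support, contained in $(a,b)$. Then for ${\rm Im}\,\la\ge0$,
\[\lim_{b\to\iy}g^*U_n(a,b;\la)\,g\ \Psi=A_n(\la)\Psi.\]
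For complex $\la$ the vector $C_n(\la)\Psi=e^{-in\la b}\,e_n^*\,U_n(a,b;\la-i/2)\,g\ \Psi$ does not depend on $a$ or $b$. Its transform is $\hat\Psi$ with $n$ of the variables set equal to the $n$-string with center $\la$.

\noi{\bf Proof}. For two spins $1/2$ we have $\Delta_{12}=(M_1-M_2)P$, where $P$ is the transposition. So by (\ref{K}) the matrix $1-iuP$, with $u=\la-\mu$, intertwines $V_1(\la)\otimes V_1(\mu)$ with $V_1(\mu)\otimes V_1(\la)$. Put $A^b=g^*U_1g$ and $C^b=e_1^*U_1g$. By (ii) the $C^b(\la)$ commute with each other, and
\be C^b(\mu)A^b(\la)=(1-i/u)\,A^b(\la)C^b(\mu)+(i/u)\,A^b(\mu)C^b(\la).\label{ex}\ee
To the right of the support nothing can be absorbed, so a spin which ends at $e_n$ stays at $e_n$ there. To the left of the support it stays at $g$. This gives the independence of $a$ and $b$.

We show that $\Om^*C_1(k_1)\cdots C_1(k_N)\Psi=\hat\Psi(k)$. By (iii) the left side is the integral of $\Psi$ against
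\[e^{-ib\sum k_j}\,(e_1^{\otimes N})^*\,e^{K(b-x_N)}E\cdots e^{K(x_2-x_1)}E\,g,\qquad K=\sum_jik_jM_j-\sum_{j<l}S_j^+S_l^-.\]
For distinct $k_j$ expand $Eg$ in eigenvectors of $K$. The one with eigenvalue $ik_j$ gives a term proportional to $e^{-ik_jx_1}$. For $j=1$ the eigenvector is $e_1\otimes e_0\otimes\cdots\otimes e_0$. The corresponding left eigenvector has components $l_1=1$ and $l_j=i(l_1+\cdots+l_{j-1})/(k_1-k_j)$. So the coefficient is $\sum l_j=\prod_{j>1}(1+i/(k_1-k_j))$. In this term the first spin stays at $e_1$, and the others give the same function for $k_2,\ldots,k_N$. By induction and symmetry in $k$ we obtain (\ref{B}).

Next apply $\Om^*C_1(k_1)\cdots C_1(k_N)$ to $A^b(\la)\Psi$, and move $A^b(\la)$ to the left by (\ref{ex}). With $\mu=k_j-i/2$, the coefficient $1-i/u$ is the $j$th factor of (\ref{A}) for $n=1$. In each of the other terms $C^b(\la)$ acts on a fixed vector of bounded support, which gives a factor $O(e^{-b\,{\rm Im}\,\la})$. The remaining factors are $O(e^{cb})$, where $c$ depends only on $N$ if $k$ is a union of strings. This proves the first statement for $n=1$ and large ${\rm Im}\,\la$. It follows that $A^b(\la)$ is then the compression of $A_1(\la)$ to $\F(a,b)$.

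Finally let $\la_j=\la-i(n+1-2j)/2$. On symmetric tensors $\sum_{j<l}\Delta_{jl}=\sum_j(n+1-2j)M_j$. So by (\ref{K}) the symmetric tensors in $V_1(\la_1)\otimes\cdots\otimes V_1(\la_n)$ form the probe $V_n(\la)$. Hence $C_n(\la)=\prod C_1(\la_j)$, which proves the second statement. Also $g^*U_ng=\prod A^b(\la_j)$, and for large ${\rm Im}\,\la$ this converges strongly to $\prod A_1(\la_j)=A_n(\la)$. Both sides of the first statement are analytic for ${\rm Im}\,\la>-1/2$, so the lemma follows.

\noi{\bf Lemma 5}. There is a linear functional $\zeta$ on $\bV$, independent of $\la$ and vanishing on $g$, such that for real $\la$ and $\Psi$ of bounded support
\be Z_n(\la)\Psi=\int_{-\iy}^\iy e^{-in\la x}\,\zeta\,\bU(-\iy,x;\la)\,g\ \Psi\,dx.\label{int}\ee

\noi{\bf Proof}. We use the fact that $V'=V_n(\la+i/2)\otimes V_n(\la-i/2)$ has a one-dimensional subprobe with quotient $\bV(\la)$; compare \cite{CP}. To verify it, realize the $j$th factor by homogeneous polynomials in $\xi_j,\eta_j$, with $S_j^+=\xi_j\pl_{\eta_j}$, $S_j^-=\eta_j\pl_{\xi_j}$ and $M_j=\xi_j\pl_{\xi_j}$. The operator
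\[\iota=\xi_1\pl_{\xi_2}+\eta_1\pl_{\eta_2}\]
maps $V'$ to $\bV$ and commutes with $S^\pm$ and $M$. Its kernel is spanned by the singlet $(\xi_1\eta_2-\eta_1\xi_2)^n$, whose normalization we call $s$. We have
\[\Delta_{12}=(\xi_1\pl_{\xi_2})(\eta_2\pl_{\eta_1})-(\xi_2\pl_{\xi_1})(\eta_1\pl_{\eta_2}),\]
and therefore
\[\Delta_{12}\,\iota-\iota\,\Delta_{12}=\eta_1\pl_{\eta_2}(M_1-M_2)-\xi_1\pl_{\xi_2}(\eta_1\pl_{\eta_1}-\eta_2\pl_{\eta_2}).\]
On $V'$ the two degrees are equal, so the right side is $\iota\,(M_1-M_2)$. By (\ref{K}) this says that $\iota$ intertwines the two operators $K$. In particular $s$ is an eigenvector of $K$. The eigenvalue is $in\la$, because $Ms=ns$, $S^-s=0$, and $M_1-M_2$ and $\Delta_{12}$ have expectation zero in $s$.

It follows that $s^*(K-in\la)=\zeta_0\,\iota$ for a functional $\zeta_0$ which is independent of $\la$ and supported where $M=n$. Also $s^*E=s^*F=0$. If $U'$ is the operator of $V'$, the differential equation and (ii) give
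\[e^{-in\la b}\,s^*U'(a,b)\,g=\int_a^be^{-in\la x}\,\zeta_0\,\bU(a,x)\,\iota g\,dx.\]
Here $\iota g$ is a multiple of $g$.

By Lemma~4 and (\ref{Z}),
\be Z_n(\la)=(2\pi n)^{-1/2}A_n(\la+i/2)\,C_n(\la).\label{ZC}\ee
So $Z_n(\la)\Psi$ is a constant times the limit of $e^{-in\la b}(e_0\otimes e_n)^*U'(a,b)\,g\,\Psi$ as $b\to\iy$. The functional $(e_0\otimes e_n)^*$ is a multiple of $s^*$ plus $\zeta_1\iota$, where $\zeta_1g=0$. The second part contributes $\zeta_1\bU(a,b)\,\iota g\,\Psi$, which tends to zero. This proves (\ref{int}).

\bc{\bf IV. Cutting the Line}\ec

Translating a vector by $Lx$ multiplies $Z_n(\la)$ by $e^{-in\la Lx}$, and so shifts $y$ by $nx$. We may therefore put the cut at the origin. By (i) and Lemma~4, for $\Psi\in\F^-$,
\be A_n(\la)\Psi=(1\otimes J_\la)\,w(\la)\Psi.\label{AJ}\ee
The same holds for $\bA$, with the $w$ and $J$ of the probe $\bV$.

Let $\Pi$ be the reflection $x\to-x$. By (\ref{B}) it replaces $\hat\Psi(k)$ by $\hat\Psi(-k)$. Put $\tilde Z_n(\la)=\bA(\la)^*Z_n(\la)$. Then (\ref{A}), (\ref{Z}) and (\ref{bA}) give
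\be\Pi\,\Th_n(\la)\,\Pi=\Th_n(-\la),\qquad\Pi\,Z_n(\la)\,\Pi=\tilde Z_n(-\la).\label{refl}\ee

\noi{\bf Proof of Lemma 1}. It is enough to show that $\Th=\Th^-+\Th^++O(1)$, where $\Th=\Th_n(\la)$ and $\Th^\pm$ are its compressions to $\F^\pm$. The general case follows by compression and induction. In this proof the implied constants depend only on $n$.

By (i) we have $A_n=w_+w$, where $w_+=g^*U_n(0,\iy)$ is an isometry from $V_n\otimes\F^+$ to $\F^+$. By (\ref{I}), $w_+=A_n\,I$, where $I$ stands for $I_\la\otimes1$. This and (\ref{AJ}) show that $w$ and $w_+$ are differentiable in $\la$ on each sector. It also shows that $-iw_+^*w_+'=I^*\Th I+O(1)$. Put $\Xi=-iw^*w'$, an operator on $\F^-$. Then
\be\Th=\Xi\otimes1+w^*\,(I^*\Th I)\,w+O(1),\label{star}\ee
where $I^*\Th I$ acts on $V_n\otimes\F^+$.

Apply this to vectors with at most $2n$ particles to the right of the cut. The inner $\Th$ then acts on at most $3n$ particles, so it is $O(1)$. Taking no particles on the right gives $\Xi=\Th^-+O(1)$. Therefore
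\be\Th=\Th^-\otimes1+O(1)\quad\textrm{on vectors with a bounded number of particles on the right.}\label{few}\ee
(For a bound other than $2n$ the argument is the same, and the constant depends on the bound.) By (\ref{refl}), $\Th=1\otimes\Th^++O(1)$ on vectors with at most $n$ particles on the left. The range of the isometry $I$ consists of such vectors. Hence $I^*\Th I=1\otimes\Th^++O(1)$ on all of $V_n\otimes\F^+$. Substitute this into (\ref{star}). Since $w$ is an isometry which does not act on $\F^+$, the lemma follows.

\medskip
For the other two lemmas we fix $n$, write $Z=Z_n$, and let $w$, $I$, $J$ refer to $\bV$. Let $\a$ run over an orthonormal basis of $\bV$. Splitting (\ref{int}) at the origin and using (i) gives
\be Z(\la)=Z^-(\la)+\sum_\a w_\a(\la)\,Z^\a(\la).\label{split}\ee
Here $Z^-$ is the integral over $x<0$, and
\[w_\a(\la)=\a^*w(\la),\qquad Z^\a(\la)=\int_0^\iy e^{-in\la x}\,\zeta\,\bU(0,x;\la)\,\a\,dx.\]
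The operators $Z^-$ and $w_\a$ act on $\F^-$, while $Z^\a$ acts on $\F^+$. We express each of them through operators on the whole line.

Since $Z^\a(\la)\Om$ is bounded, (\ref{split}) and (\ref{AJ}) give on $\F^-$
\be Z^-(\la)=Z(\la)+O(1),\qquad w_\a(\la)=(J_\la\a)^*\,\bA(\la).\label{left}\ee
Here $(J_\la\a)^*$ is the inner product with $J_\la\a$ in the factor to the right of the cut.

For $Z^\a$, fix $\la_0$ and let $\phi_\beta$ be the truncation of $I_{\la_0}\beta$ to a large fixed interval $(-a,0)$, where $\beta$ runs over the basis. By (\ref{I}) the matrix $\Om^*w_\a(\la)\phi_\beta$ is invertible for $\la$ near $\la_0$. Apply (\ref{split}) to $\phi_\beta\otimes\Psi^+$ and project onto the vacuum of $\F^-$. We find that near $\la_0$
\be Z^\a(\la)\Psi^+=\sum_\beta c_{\a\beta}(\la)\,\Om^*Z(\la)(\phi_\beta\otimes\Psi^+)+O(\|\Psi^+\|),\label{right}\ee
with smooth $c_{\a\beta}$. So $Z^-$ and $Z^\a$ have norm $O(\sqrt L)$ as maps into $L^2$ of any bounded $\la$-interval. In this sense (\ref{split})--(\ref{right}) extend to vectors of unbounded support.

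\noi{\bf Proof of Lemma 2}. Let $\Th$ be $\Th_m$ at a fixed point. Inserting a cutoff in $\la$ on both sides of $\Op(h)$ changes $W_n(h)$ by $O(1/L)$. Since $Z$ has norm $O(\sqrt L)$, it is enough to show that $\Th^-Z-Z\Th^-$ has norm $O(L)$ as a map into $L^2$ of a bounded interval.

By (\ref{Z}), $[\Th,Z(\la)]$ is a bounded function of $\la$ times $Z(\la)$. This settles the case $x=\iy$. It also gives $[\Th^-,Z^-]=O(L)$, because on $\F^-$ we have $\Th^-=\Th+O(1)$ and $Z^-=Z+O(1)$, while $\|\Th\|=O(L)$.

By the adjoint of (\ref{few}), $\Th^-(J_\la\a)^*=(J_\la\a)^*\Th+O(1)$. Since $\Th$ commutes with $\bA$, (\ref{left}) gives $[\Th^-,w_\a(\la)]=O(1)$. This commutator and $Z^\a$ act on different factors. So the sum in (\ref{split}) contributes $O(\sqrt L)$, and the lemma is proved.

\noi{\bf Proof of Lemma 3}. We need three facts: a rule for shifting $y$, an exclusion principle, and a support property. Each holds equally when $\F$ is tensored with another Hilbert space. Put $\tau=(T\ph)_n$.

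\noi{\bf The shift}: Let $D(\la)$ be a unitary multiplier with $D'=i\beta L\,(T\nu)_nD$, where $\beta$ is a constant. Suppose that $\nu\to\ph$ on $v$. By this we mean that for each neighborhood of $\ph$, the part of $v(\la)$ on which $\nu$ lies outside it tends to zero in $L^2_{\rm loc}$. Then the measure of $Dv$ is the image of that of $v$ under $y\to y-\beta\tau(p)$.

Indeed, on a fixed configuration $D$ is a scalar phase, and Egorov's theorem gives
\[D^*\,\Op(h)\,D=\Op\big(h(y-\beta(T\nu)_n(p),p)\big)+O(1/L).\]
The error is uniform, because each derivative of $(T\nu)_n$ is bounded on $\M$. The symbol on the right depends continuously on $\nu$, with all its derivatives. So we may replace $\nu$ by $\ph$.

Removing one string changes $\nu$ by a mass $1/L$. Hence if $\nu\to\ph$ in probability in $\Psi$, then $\nu\to\ph$ on $L^{-1/2}Z\Psi$.

\noi{\bf The exclusion principle}: This is the case $x=\iy$. The statement about the marginal follows from the remark after (\ref{Z}). For the bound, choose the square roots in (\ref{Pl}) so that $\omega_{nm}>0$ for $n\ne m$ and $\omega_{nn}(u)=u/\sqrt{u^2+n^2}$. Multiplication of $\hat\Psi$ by $\prod(2\pi n_j)^{-1/2}\prod\omega_{n_jn_l}(p_j-p_l)$ identifies $\F$ with a product of fermionic Fock spaces, one for each string length.

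Let $c(\la)$ be the annihilation operator in the $n$th of these. By (\ref{Z}), $Z=Dc$, where $D$ is multiplication by $A_n(\la+i/2;\bs)/\prod_j\omega_{nn_j}(\la-p_j)$. This is smooth and unimodular, and $D^2=\bA$ by (\ref{bA}). The one-particle density matrix of a fermionic state is at most 1. So for real $h\in C_c^\iy(\R^2)$,
\[L^{-1}\|\Op(h)\,c\,\Psi\|^2\le L^{-1}\|\Op(h)\|_{\rm HS}^2=\frac1{2\pi}\iint h^2.\]
Thus the measure of $L^{-1/2}c\,\Psi$ is at most $dy\,dp/2\pi$ on $\R^2$. The shift, with $\beta=1/2$, preserves this bound.

\noi{\bf The support property}: If $\Psi\in\F(-\iy,0)$, then the measure of $L^{-1/2}\tilde Z\Psi$ is supported in $y\le0$.

To see this, suppose first that $\Psi$ has bounded support. By (\ref{bA}) and (\ref{ZC}),
\[\tilde Z(\la)\Psi=(2\pi n)^{-1/2}\,A_n(\bar\la+i/2)^*\,C_n(\la)\Psi.\]
The right side is analytic and bounded in the strip $0\le{\rm Im}\,\la\le1/2$. On the upper edge $\la=\xi+i/2$ the first operator is unitary. The second, by Lemma~4 with $b=0$, is $e_n^*U_n(a,0;\xi)\,g$, which is a contraction by (iv). Moving the contour to that edge gives
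\[\Big\|\int e^{iLy\la-\la^2}\,\tilde Z(\la)\Psi\,d\la\Big\|\le c\,e^{-Ly/2}\,\|\Psi\|,\]
where $c$ does not depend on $\Psi$. By continuity the bound holds for all $\Psi\in\F(-\iy,0)$, and it gives the support property.

By (\ref{refl}) and translation, if $\Psi\in\F(-a,\iy)$ with $a$ fixed, then the measure of $L^{-1/2}Z\Psi$ is supported in $y\ge0$. By (\ref{right}) the same is true of $L^{-1/2}Z^\a\Psi$ for any $\Psi$.

\medskip
Now suppose $\Psi$ has height $\ph$ at $0$, and regard it as a vector in $\F\otimes\F^+$. Pass to a subsequence on which all the measures below exist. By (\ref{split}) and (\ref{left}), $L^{-1/2}Z\Psi=v^-+v^++o(1)$ in $L^2_{\rm loc}$, where
\[v^-=L^{-1/2}(\bA\tilde Z\otimes1)\Psi,\qquad v^+=L^{-1/2}\sum_\a(J_\la\a)^*\,(\bA\otimes1)\,Z^\a\Psi.\]

By the support property and the shift with $\beta=1$, the measure of $v^-$ is supported in $y\le-\tau(p)$. By the exclusion principle, applied in the first factor, it has marginal $\ph_n$ and gives no mass to the curve $y=-\tau(p)$.

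Since $Z^\a$ acts on the second factor and has norm $O(\sqrt L)$, we have $\nu\to\ph$ in the first factor of $L^{-1/2}Z^\a\Psi$. So the shift applies to it also. Since $J_\la$ is smooth and independent of $L$, the measure of $v^+$ is supported in $y\ge-\tau(p)$.

The two measures are therefore mutually singular, and $\mu_n$ is their sum. Its restriction to $y<-\tau(p)$ is the measure of $v^-$, which has marginal $\ph_n$. This proves Lemma~3 and completes the proof of Theorem~1.

\bc{\bf V. Condensates}\ec

Let $r\ge0$ and $\kappa$ be piecewise continuous real functions with bounded support, with $\int r>0$. They are the initial density and momentum. Put
\[\gamma(x)=\sqrt{r(x/L)}\ \exp\Big(i\int_0^x\kappa(x'/L)\,dx'\Big).\]
Let $\Psi_0$ be the normalized product $\prod_{j=1}^N\gamma(x_j)$, where $N=\lfloor L\int r\rfloor$.

The initial heights are given by a finite-dimensional problem. Consider the equation for a density matrix $\varrho$ on $V_m$,
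\be\varrho'=[\gamma S^+-\bar\gamma S^-+i\la M,\ \varrho]+S^-\varrho\,S^+-\tfrac12(S^+S^-\varrho+\varrho\,S^+S^-).\label{Lind}\ee
When $\gamma$ is a constant $\sqrt r$, the solution which starts from $gg^*$ is bounded. So it has a Ces\`aro limit $\varrho_\iy$, which is stationary. Put $q_m(\la,r)={\rm tr}\,(M\varrho_\iy)$.

\noi{\bf Theorem 2}. The state $\Psi_0$ satisfies all the hypotheses of Theorem~1, including the one in (c). Its heights are determined by
\be(\theta\,\Phi^0(x))_m(\la)=\int_{-\iy}^xq_m\big(\la-\kappa(x'),\,r(x')\big)\,dx'.\label{cond}\ee

\noi{\bf Remark}. For $m=1$ one finds $q_1=r/(\la^2+\frac14+2r)$. The density of holes of 1-strings is then $1/2\pi$ times
\[1-q_1(\la+i/2,r)-q_1(\la-i/2,r)=\frac{\la^2(\la^2+2r+1)}{(\la^2+2r)^2+\la^2}.\]
This agrees with the formulas obtained for the uniform condensate by the quench action method \cite[(67), (69)]{PCE}.

\noi{\bf Proof}. We must establish (\ref{cond}), and then show that no mass is lost to very long or very fast strings.

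The vector $\Psi_0$ is the normalized $N$-particle component of the coherent state with amplitude $\gamma$. That component has probability at least $cL^{-1/2}$. Divide the part of a bounded interval containing the support of $\gamma$ which lies left of $Lx$ into $O(L/\ell)$ intervals $I$ of length $\ell$, the last possibly shorter. By Lemma~1,
\[\Th_m^{(-\iy,Lx)}=\sum_I\Th_m^I+O(L/\ell)\]
on these states. In the coherent state the $\Th_m^I$ are independent and have bounded second moments, so for fixed $\ell$ their sum has variance $O(L)$. The sum commutes with $N$. So in $\Psi_0$ its mean square deviation from the coherent mean is $O(L^{3/2})$.

It remains to compute that mean. Let $I=(a,b)$. In the proof of Lemma~1 we saw that $\Th_m^I=\Xi+O(1)$, with the cut at $b$. Since $\pl_\la K=iM$, Duhamel's formula gives
\[\Xi=\int_a^bg^*\,U_m(a,x)^*\,M\,U_m(a,x)\,g\,dx\]
on $\F(I)$. So the mean of $\Th_m^I$ is $\int_I{\rm tr}\,(M\varrho)\,dx+O(1)$, where $\varrho(x)$ is the reduced state of the spin. By the quantum It\^o formula \cite{HP} it satisfies (\ref{Lind}), with $\varrho(a)=gg^*$.

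As $L\to\iy$, the functions $r(x/L)$ and $\kappa(x/L)$ become constant on all but $O(1)$ of the intervals. Conjugating $\varrho$ by $e^{iM\arg\gamma}$ replaces $\gamma$ by $\sqrt r$ and $\la$ by $\la-\kappa$. Now let $L\to\iy$ and then $\ell\to\iy$. We find that $(\theta\nu(x))_m(\la)$ tends in probability to the right side of (\ref{cond}). Since $\M$ is compact and $\theta$ is injective, the heights exist and satisfy (\ref{cond}). They are constant in $x$ on either side of the support, so they have the required limits.

For the mass, let $\varrho=\varrho_\iy$ and let $\langle\cdot\rangle$ denote expectation in it. Stationarity of $\langle M\rangle$ gives
\[\langle S^+S^-\rangle=\sqrt r\,\langle S^++S^-\rangle\le2\sqrt r\,\langle S^+S^-\rangle^{1/2},\]
so $\langle S^+S^-\rangle\le4r$. The nonzero eigenvalues of $S^+S^-$ are at least $m$. Hence $1-\varrho_{00}\le4r/m$, and so $|\varrho_{20}|\le2\sqrt{r/m}$ and $|\varrho_{21}|\le4r/m$. The $(1,0)$ entry of (\ref{Lind}) reads
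\[(m/2-i\la)\,\varrho_{10}=\sqrt{rm}\,(\varrho_{00}-\varrho_{11})-\sqrt{2r(m-1)}\,\varrho_{20}+\sqrt{2m(m-1)}\,\varrho_{21}.\]
The right side is $\sqrt{rm}\,(1+O(m^{-1/2}))$, uniformly in $\la$ and in bounded $r$. Therefore
\[q_m(\la,r)\ge\varrho_{11}\ge|\varrho_{10}|^2=\frac{rm}{\la^2+m^2/4}\,\big(1+O(m^{-1/2})\big).\]
Since $\int\theta_{mn}=2\pi\min(m,n)$, integration of (\ref{cond}) over $\la$ gives
\[|\Phi^0(\iy)|\ge\sum_n\min(m,n)\,\Phi_n^0(\iy)(\R)\ge\big(1-O(m^{-1/2})\big)\int r.\]
Let $m\to\iy$. The opposite inequality holds by lower semicontinuity. So $|\Phi^0(\iy)|=\int r=\lim N/L$, and the theorem is proved.

\end{document}
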